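\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

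\title[Sheets in arbitrary characteristic]{Sheets of reductive Lie algebras in arbitrary characteristic: Spaltenstein's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Spaltenstein's conjecture that every sheet of the Lie algebra of a connected reductive group contains exactly one nilpotent orbit, with no restriction on the characteristic. We also extend to all characteristics Borho's classification of sheets, describe the orbits in the normalization of a sheet, and compute the nilpotent orbit of each sheet.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}
In characteristic $0$, each sheet of a reductive Lie algebra contains a single nilpotent orbit, and the sheets are classified by parabolic induction~\cite{BK,Bo}. In bad characteristic there are sheets that do not come from any proper parabolic subgroup and still contain infinitely many orbits modulo the centre. Spaltenstein~\cite{Sp1} conjectured in 1982 that the nilpotent orbit is nevertheless unique. We prove this conjecture, by adapting a construction used by Achar, Henderson, Juteau and Riche~\cite{AHJR} for the modular generalized Springer correspondence.

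\subsection{Statement of the main results}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\ge0$, with Lie algebra $\fg$. For $d\ge0$ put
\[
\fg_{(d)}=\{x\in\fg \mid \dim G\cdot x=d\}.
\]
The \emph{sheets} of $\fg$ are the irreducible components of these locally closed subsets.

\begin{thm}\label{thm:main}
Every sheet of $\fg$ contains exactly one nilpotent orbit. The same is true of every connected component of $\fg_{(d)}$.
\end{thm}

By a \emph{toral centralizer} in $G$ we mean a subgroup $M=G_s^\circ$ with $s\in\fg$ semisimple. Let $\fz_M$ be the space of $M$-fixed vectors in $\Lie M$, and let $\fz_M^\circ=\{a\in\fz_M\mid G_a^\circ=M\}$. For a nilpotent orbit $\cO$ of $M$, set $d=\dim G/M+\dim\cO$ and
\[
Y_{(M,\cO)}=G\cdot(\fz_M^\circ+\cO),\qquad S_{(M,\cO)}=\overline{Y_{(M,\cO)}}\cap\fg_{(d)}.
\]
We will see that $S_{(M,\cO)}$ contains exactly one nilpotent orbit, which we denote by $\Ind_M^G(\cO)$. We call a nilpotent orbit \emph{rigid} if it is not induced in this sense from a proper toral centralizer. Finally, $N_G(M,\cO)$ denotes the stabilizer of $\cO$ in $N_G(M)$.

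\begin{thm}\label{thm:class}
For every pair $(M,\cO)$ as above we have
\begin{equation}\label{eqn:union}
S_{(M,\cO)}=\bigcup_{a\in\fz_M}G\cdot\bigl(a+\Ind_M^{G_a^\circ}(\cO)\bigr),
\end{equation}
and the $G$-orbits in the normalization of $S_{(M,\cO)}$ are in canonical bijection with $\fz_M/N_G(M,\cO)$. The assignment $(M,\cO)\mapsto S_{(M,\cO)}$ induces a bijection
\[
\{\text{pairs $(M,\cO)$ with $\cO$ rigid in $M$}\}/G\ \longleftrightarrow\ \{\text{sheets of $\fg$}\}.
\]
\end{thm}

No condition is imposed on $p$ or on the isogeny type of $G$.

\subsection{Overview of the proof}
When $M$ is a Levi subgroup and $k=\mathbb{C}$, the variety $S_{(M,\cO)}$ is the one studied in~\cite[\S3.4]{AHJR}, following Lusztig~\cite{Lu2} and Bonnaf\'e~\cite{Bn}. There it is normalized relative to the Galois covering of $Y_{(M,\cO)}$ with group $N_G(M,\cO)/M$. The decisive fact is that, under suitable hypotheses, all the branches of the covering come together over the induced orbit. This controls the restriction to that orbit of the $\IC$-extension of the covering; see~\cite[\S3.6]{AHJR}. The proof uses a model of the normalization built from a parabolic subgroup.

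We keep the relative normalization and run the argument in the opposite direction, since no parabolic subgroup is available. The normalization $\tX$ maps to $\fz_M$. We show that the direct image of $\IC(\tX)$ is a summand of a family of Springer sheaves, so that its restriction to each fibre is semisimple. Its lowest cohomology sheaf then shows that distinct components of a fibre cannot meet. Since the fibres are connected, they are irreducible (Theorem~\ref{thm:fibres}). The fibre over $0$ yields Theorem~\ref{thm:main}.

Two facts are taken from the classification of nilpotent orbits: their finiteness, and the dimension formula for Springer fibres (Theorem~\ref{thm:input}). The rest of the proof is case-free.

\subsection{Remarks on earlier work}
Theorems~\ref{thm:main} and~\ref{thm:class} go back to Borho--Kraft~\cite{BK} and Borho~\cite{Bo} when $p=0$. For good characteristic, see Premet--Stewart~\cite{PS}. In bad characteristic, Spaltenstein verified his conjecture for the classical groups~\cite{Sp1}, for $\mathbf{E}_6$~\cite{Sp2}, and for $\mathbf{F}_4$ with $p=2$~\cite{Sp3}. Summerfield~\cite{Su} treats, for all $p$, the classes $Y_{(M,\cO)}$ in which $M$ is a Levi subgroup. As far as we know, the conjecture was open in general, and in particular for $\mathbf{E}_7$ and $\mathbf{E}_8$ at their bad primes.

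Reading off branches from the lowest cohomology of an $\IC$ complex is a device of Beynon--Spaltenstein~\cite{BS}. For $p=0$, Losev~\cite{Lo} studies closely related families by means of Poisson deformations.

\subsection{Explicit determination of the induced orbit}
Theorem~\ref{thm:j} shows that the Springer representation of $\Ind_M^G(\cO)$ is obtained from that of $\cO$ by truncated induction. For Levi subgroups this is due to Lusztig--Spaltenstein~\cite{LS}. The idea of labelling sheets in this way comes from Lusztig's strata of the group $G$; see~\cite{Lu3,Ca}.

\subsection{Organization of the paper}
Section~\ref{sec:gen} collects the background. Section~\ref{sec:norm} studies the relative normalization, and Section~\ref{sec:ind} deduces Theorems~\ref{thm:main} and~\ref{thm:class}. Section~\ref{sec:comp} computes the induced orbits.

\section{Generalities}\label{sec:gen}

\subsection{Some notation}
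Varieties and stabilizers are taken with their reduced structure. Fix a Borel subgroup $B=TU$, with Lie algebra $\fb=\ft\oplus\fu$. Let $W$ be the Weyl group, $N=\dim U$, and $\cN_G$ the nilpotent cone. Put $\cB=G/B$ and $\cB_x=\{gB\mid g^{-1}\cdot x\in\fb\}$ for $x\in\fg$.

The following standard facts hold for all $p$; see~\cite{Br,Ja}.
\begin{enumerate}
\item[(J1)] A semisimple element of the Lie algebra of a connected linear algebraic group lies in the Lie algebra of a maximal torus. If $a\in\ft$ and $x\in a+\fu$, then the semisimple part of $x$ is $U$-conjugate to $a$, and its nilpotent part lies in $\fu$.
\item[(J2)] For $s\in\ft$, the group $M=G_s^\circ$ is reductive. Its roots are the $\alpha$ with $d\alpha(s)=0$, and its Lie algebra $\fm$ is the centralizer of $s$ in $\fg$. Moreover $U_s=U\cap M$.
\item[(J3)] If $x=s+n$ is a Jordan decomposition, then $G_x=G_s\cap G_n$.
\end{enumerate}

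\subsection{Nilpotent orbits}
The next result was completed by Holt and Spaltenstein~\cite{HS}, whose paper gives references for the cases known earlier. Both assertions depend only on the adjoint group, by~\cite[\S2.7]{Ja}.

\begin{thm}\label{thm:input}
For every connected reductive group $G$ over $k$:
\begin{enumerate}
\item the number of $G$-orbits in $\cN_G$ is finite;
\item $\dim G\cdot e+2\dim\cB_e=2N$ for all $e\in\cN_G$.
\end{enumerate}
\end{thm}

\subsection{Decomposition classes}\label{ss:classes}
If $M\supset T$ is a toral centralizer, then $\fz_M$ is the intersection of the kernels of the $d\alpha$ on $\ft$, for $\alpha$ a root of $M$. The subset $\fz_M^\circ$ is the complement of finitely many hyperplanes in $\fz_M$. For $a\in\fz_M$, the group $M$ is also a toral centralizer in $G_a^\circ$.

A toral centralizer $L$ in $M$ is a toral centralizer in $G$. Indeed, we may assume that $M=G_s^\circ$ and $L=M_{s'}^\circ$ with $s,s'\in\ft$, and then $L=G_{s+cs'}^\circ$ for general $c\in k$.

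By the Jordan decomposition and Theorem~\ref{thm:input}(1), the sets $Y_{(M,\cO)}$ form a finite partition of $\fg$ into irreducible constructible subsets. They are indexed by the $G$-conjugacy classes of pairs $(M,\cO)$. By (J3), all orbits in $Y_{(M,\cO)}$ have dimension $d=\dim G/M+\dim\cO$. By semicontinuity, the orbits in its closure have dimension at most $d$, and $S_{(M,\cO)}$ is open in that closure.

\begin{lem}\label{lem:sheets}
The sheets of $\fg$ are the maximal sets among the $S_{(M,\cO)}$. We have $S_{(M,\cO)}=S_{(M',\cO')}$ if and only if $(M,\cO)$ and $(M',\cO')$ are conjugate.
\end{lem}

\begin{proof}
Each $\fg_{(d)}$ is a finite union of sets $S_{(M,\cO)}$, and these are irreducible and closed in $\fg_{(d)}$. This gives the first claim. The second holds because two dense constructible subsets of an irreducible variety meet.
\end{proof}

\subsection{Perverse sheaves}
We use $\Qlb$-sheaves for a prime $\ell\ne p$, and ignore Tate twists. Direct images are derived unless we write $R^0$. For $Z$ irreducible, $\IC(Z)$ is the intersection complex with constant coefficients, normalized to be perverse. We need the following facts from~\cite{BBD}.
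\begin{enumerate}
\item[(P1)] Let $\dim Z=m$, and let $\cL$ be a local system on a smooth dense open subset $j:Z_0\hookrightarrow Z$. Then $\IC(Z,\cL)$ has no cohomology in degrees $<-m$, and $\cH^{-m}\IC(Z,\cL)=R^0j_*\cL$. In particular, $\cH^{-m}\IC(Z)=\Qlb$ if $Z$ is normal.
\item[(P2)] Direct image under a finite morphism commutes with intermediate extension. It sends $\IC$ to $\IC$ if the morphism is birational.
\item[(P3)] Let $\mu:Z'\to Z$ be proper, with $Z'$ smooth and irreducible of dimension $m$. If $\mu$ is \emph{semismall}, meaning that $\dim Z'\times_ZZ'\le m$, then $\mu_*\Qlb[m]$ is a semisimple perverse sheaf. This is a case of the decomposition theorem.
\end{enumerate}

\begin{lem}\label{lem:relevant}
In the situation of \textup{(P3)}, let $Y\subset Z$ be irreducible and locally closed. Assume that the fibres over $Y$ have dimension $b$, with $\dim Y+2b=m$. Then $\IC(\overline Y)$ is a direct summand of $\mu_*\Qlb[m]$.
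\end{lem}

\begin{proof}
Over a dense open subset of $Y$, the cohomology sheaf in degree $-\dim Y$ is $R^{2b}\mu_*\Qlb$. This is the permutation local system on the $b$-dimensional components of the fibres, so it has a constant summand. By the support condition, only the simple summands of $\mu_*\Qlb[m]$ with support $\overline Y$ contribute to it.
\end{proof}

\section{Study of a relative normalization}\label{sec:norm}

In this section we fix a toral centralizer $M\supset T$ and an orbit $\cO\subset\cN_M$. We abbreviate
\[
\fz=\fz_M,\quad \fz^\circ=\fz_M^\circ,\quad r=\dim\fz,\quad d=\dim G/M+\dim\cO,\quad X=\overline{Y_{(M,\cO)}}.
\]
We also write $B_M=B\cap M$, $\fu_M=\fu\cap\fm$ and $N_M=\dim\fu_M$.

\subsection{Overview}
Consider the smooth variety $\tY=G\times^M(\fz^\circ\times\cO)$, of dimension $d+r$, and the morphisms
\[
\varpi:\tY\to X,\quad g*(s,n)\mapsto g\cdot(s+n),
\qquad
f:\tY\to\fz,\quad g*(s,n)\mapsto s.
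\]
The finite group $\Gamma=N_G(M,\cO)/M$ acts on $\tY$ by
\[
\gamma\cdot(g*(s,n))=g\gamma^{-1}*(\gamma\cdot s,\gamma\cdot n).
\]
By uniqueness of the Jordan decomposition, the nonempty fibres of $\varpi$ are the $\Gamma$-orbits. The morphism $\varpi$ may be inseparable, which will cause no difficulty.

Let $\tX$ be the normalization of $X$ in the function field $k(\tY)$. It is a normal affine variety with a finite surjection to $X$, still denoted $\varpi$. The action of $G\times\Gamma$ extends to $\tX$ by functoriality. By Zariski's main theorem, $\tY$ is an open subset of $\tX$.

\begin{thm}\label{thm:fibres}
The map $f$ extends to a $G$-invariant, $\Gamma$-equivariant surjection $f:\tX\to\fz$. For every $a\in\fz$, the fibre $F_a=f^{-1}(a)$ is irreducible of dimension $d$ and contains a dense $G$-orbit.
\end{thm}

The proof will be completed in \S\ref{ss:proof}.

\subsection{Geometry}

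\begin{lem}\label{lem:extend}
The map $f$ extends to a surjection $\tX\to\fz$. The morphism $\nu=(\varpi,f):\tX\to\fg\times\fz$ is finite, and its image is
\begin{equation}\label{eqn:Z}
Z^G=\overline{\{(g\cdot(s+n),s)\mid g\in G,\ s\in\fz,\ n\in\cO\}}.
\end{equation}
\end{lem}

\begin{proof}
Embed $G$ as a closed subgroup of some $\mathrm{GL}(V)$. The weights $\lambda$ of $V$ generate the character lattice of $T$, so the $d\lambda$ span $\ft^*$. Now $d\lambda(s)$ is an eigenvalue of $g\cdot(s+n)$ on $V$. Hence $d\lambda\circ f$ is a root of the characteristic polynomial, a monic polynomial with coefficients in $k[X]$. It therefore lies in $k[\tX]$, and $f$ extends.

The morphism $\nu$ is finite because $\varpi$ is. Its image is the closure of $\nu(\tY)$, which is $Z^G$ since $\fz^\circ$ is dense in $\fz$. As $0\in\overline\cO$, we have $(a,a)\in Z^G$ for all $a\in\fz$. So $f$ is surjective.
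\end{proof}

The subspace $\fz+\fu$ is $B$-stable, and $B$ acts trivially on its quotient by $\fu$. We thus have a proper morphism
\[
\pi:G\times^B(\fz+\fu)\to\fg\times\fz,\qquad g*(a+u)\mapsto(g\cdot(a+u),a).
\]
Its source is smooth of dimension $2N+r$. Its image is closed and contains $Z^G$, because $\cO$ meets $\fu_M$. Over $a\in\fz$ it restricts to $\pi_a:G\times^B(a+\fu)\to\fg$.

\begin{lem}\label{lem:components}
Every irreducible component of $F_a$ has dimension $d$ and contains a dense $G$-orbit. The elements of $\varpi(F_a)$ have semisimple part conjugate to $a$.
\end{lem}

\begin{proof}
We have $\varpi(F_a)\subset G\cdot(a+\fu)$, so the last claim follows from (J1). By Theorem~\ref{thm:input}(1) for $G_a^\circ$, the set $\varpi(F_a)$ consists of finitely many orbits. So does $F_a$, since $\varpi$ is finite and equivariant. These orbits have dimension at most $d$ by \S\ref{ss:classes}.

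Each component of $F_a$ is $G$-stable, so it is the closure of one of these orbits. On the other hand, its dimension is at least $\dim\tX-r=d$.
\end{proof}

\begin{lem}\label{lem:connected}
Every fibre $F_a$ is connected.
\end{lem}

\begin{proof}
We first show that $k[\tX]^G=f^*k[\fz]$. Let $h\in k[\tX]^G$. We have $\tY\cong\fz^\circ\times(G\times^M\cO)$, and the second factor is a single orbit. Hence $h=f^*(u/v)$ on $\tY$, for some coprime polynomials $u,v\in k[\fz]$. The identity $f^*(v)h=f^*(u)$ then holds on $\tX$. Since $f$ is surjective, $u$ vanishes wherever $v$ does. So $v$ is constant.

The connected components of $F_a$ are closed and $G$-stable. By geometric reductivity~\cite{Ha}, disjoint closed $G$-stable subsets of an affine $G$-variety are separated by an invariant function. All invariant functions are constant on $F_a$, so there is only one component.
\end{proof}

\subsection{A family of Springer sheaves}
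Put $\cP=\pi_*\Qlb[2N+r]$.

\begin{lem}\label{lem:semisimple}
The complex $\cP$ is a semisimple perverse sheaf. So is $\cP|_{\fg\times\{a\}}[-r]$, for every $a\in\fz$.
\end{lem}

\begin{proof}
The fibre product of $\pi_a$ with itself maps to $\cB\times\cB$. The $G$-orbit labelled by $w\in W$ has dimension $N+l(w)$. The fibres over it are isomorphic to $(a+\fu)\cap w(a+\fu)$, which is empty or a translate of $\fu\cap w\fu$, of dimension $N-l(w)$. So the fibre product has dimension at most $2N$.

Hence every $\pi_a$ is semismall. Letting $a$ vary, we see that $\pi$ is semismall too. Now apply (P3), noting that $\cP|_{\fg\times\{a\}}[-r]\cong(\pi_a)_*\Qlb[2N]$ by proper base change.
\end{proof}

\begin{lem}\label{lem:generic}
The natural morphism
\[
G\times^{B_M}(\fz^\circ\times\fu_M)\to G\times^B(\fz^\circ+\fu)
\]
is an isomorphism.
\end{lem}

\begin{proof}
It suffices to treat the map $U\times^{U\cap M}(\fz^\circ\times\fu_M)\to\fz^\circ+\fu$. Let $s\in\fz^\circ$. By (J1) and (J2), an element of $s+\fu$ has the form $u\cdot(s+n)$ with $u\in U$ and $n\in\fu_M$, and $u$ is unique modulo $U_s=U\cap M$. So the map is bijective.

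Its differential is surjective, because $\mathrm{ad}(s+n)$ is invertible on $\fu/\fu_M$. Both varieties are smooth of the same dimension, so the map is \'etale. A bijective \'etale morphism is an isomorphism.
\end{proof}

\begin{prop}\label{prop:summand}
The perverse sheaf $\nu_*\IC(\tX)$ is a direct summand of $\cP$.
\end{prop}

\begin{proof}
Let $j:\fg\times\fz^\circ\hookrightarrow\fg\times\fz$ be the inclusion. By Lemma~\ref{lem:generic}, the restriction of $\pi$ over $\fg\times\fz^\circ$ factors as
\[
G\times^{B_M}(\fz^\circ\times\fu_M)\xrightarrow{\ \mu\ }G\times^M(\fz^\circ\times\cN_M)\xrightarrow{\ q\ }\fg\times\fz^\circ .
\]
Here $\mu$ is induced by the Springer map of $M$. It is proper and surjective, and it is semismall because $\pi$ is. The morphism $q$ is quasi-finite, since $G_s/M$ is finite for $s\in\fz^\circ$. It is proper, since $q\mu$ is proper and $\mu$ is surjective. Hence $q$ is finite.

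By Theorem~\ref{thm:input}(2) for $M$, the fibres of $\mu$ over $\tY$ have dimension $b=N_M-\frac12\dim\cO$. Therefore
\[
\dim\tY+2b=\dim G/M+r+2N_M=2N+r.
\]
Let $Y'=G\times^M(\fz^\circ\times\overline\cO)$ be the closure of $\tY$ in the target of $\mu$. By Lemma~\ref{lem:relevant}, $q_*\IC(Y')$ is a direct summand of $j^*\cP$.

Both $Y'$ and $f^{-1}(\fz^\circ)$ are finite over $\fg\times\fz^\circ$ with function field $k(\tY)$, and the second is normal. So $f^{-1}(\fz^\circ)$ is the normalization of $Y'$. Using (P2) twice, we obtain
\[
\nu_*\IC(\tX)\cong j_{!*}\,q_*\IC(Y').
\]
This is a direct summand of $j_{!*}j^*\cP$. The latter is a direct summand of $\cP$, because $\cP$ is semisimple.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibres}}\label{ss:proof}
In view of Lemmas~\ref{lem:extend} and~\ref{lem:components}, it remains to show that $F_a$ is irreducible. Put $Z_a=\varpi(F_a)$, a closed subvariety of $\fg$ of pure dimension $d$. Let $\varpi_a:F_a\to Z_a$ be the finite map induced by $\varpi$, and consider
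\[
\cK=(\nu_*\IC(\tX))|_{\fg\times\{a\}}[-r]\cong(\varpi_a)_*\bigl(\IC(\tX)|_{F_a}\bigr)[-r].
\]
We compute the sheaf $\cF=\cH^{-d}(\cK)$ in two ways.

First, $\tX$ is normal of dimension $d+r$. By (P1) and the exactness of $(\varpi_a)_*$, we have
\begin{equation}\label{eqn:first}
\cF\cong(\varpi_a)_*\Qlb.
\end{equation}

Second, by Proposition~\ref{prop:summand} and Lemma~\ref{lem:semisimple}, $\cK$ is a direct sum of simple perverse sheaves supported in $Z_a$. By (P1), the summands whose support has dimension less than $d$ contribute nothing to $\cF$. The others are supported on irreducible components of $Z_a$.

Choose a smooth dense open subset $j:\Omega\hookrightarrow Z_a$ on which these summands are shifted local systems. After shrinking it, we may assume that $\Omega'=\varpi_a^{-1}(\Omega)$ is smooth. The set $\Omega'$ is dense in $F_a$, because $F_a$ has pure dimension $d$. Applying (P1) to each summand gives
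\begin{equation}\label{eqn:second}
\cF\cong R^0j_*j^*\cF .
\end{equation}

Taking global sections in~\eqref{eqn:first} and~\eqref{eqn:second}, we find that
\[
\mathsf{H}^0(F_a,\Qlb)\cong\mathsf{H}^0(\Omega',\Qlb).
\]
The left-hand side has dimension $1$ by Lemma~\ref{lem:connected}. Since $\Omega'$ is smooth and dense, the dimension of the right-hand side is the number of irreducible components of $F_a$. So $F_a$ is irreducible.\qed

\section{Induction and sheets}\label{sec:ind}

\subsection{Induced orbits}
Keep the notation of Section~\ref{sec:norm}, and write $S=S_{(M,\cO)}$. For $a\in\fz$, let $\cO_a\subset\fg$ be the image of the dense orbit of $F_a$. The other orbits in $F_a$ have dimension less than $d$, and $\varpi$ preserves the dimension of orbits. Hence
\begin{equation}\label{eqn:Oa}
S=\bigcup_{a\in\fz}\cO_a .
\end{equation}
By Lemma~\ref{lem:components}, the orbit $\cO_a$ is nilpotent if and only if $a=0$. This proves the following.

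\begin{cor}\label{cor:unique}
The variety $S_{(M,\cO)}$ contains exactly one nilpotent orbit, namely $\Ind_M^G(\cO):=\cO_0$. It has dimension $\dim G/M+\dim\cO$.
\end{cor}

\begin{prop}\label{prop:Oa}
For $a\in\fz$ and $H=G_a^\circ$, we have $\cO_a=G\cdot(a+\Ind_M^H(\cO))$.
\end{prop}

\begin{proof}
Let $Z^H$ be the analogue of~\eqref{eqn:Z} for $M\subset H$, and let $e\in\Ind_M^H(\cO)$. Then $(e,0)\in Z^H$. Since $H$ fixes $a$, translation by $(a,a)$ sends $(h\cdot(s+n),s)$ to $(h\cdot(a+s+n),a+s)$ for all $h\in H$. It therefore maps $Z^H$ into $Z^G$. So $a+e\in\varpi(F_a)$.

By (J3) and Corollary~\ref{cor:unique} for $H$, the $G$-orbit of $a+e$ has dimension
\[
\dim G/H+\dim H/M+\dim\cO=d.
\]
Hence it is $\cO_a$.
\end{proof}

Together with~\eqref{eqn:Oa}, this proves~\eqref{eqn:union}.

\begin{cor}\label{cor:trans}
Let $H\supset M$ be a toral centralizer in $G$, and put $\cO'=\Ind_M^H(\cO)$. Then $S_{(H,\cO')}\subset S_{(M,\cO)}$ and $\Ind_H^G(\cO')=\Ind_M^G(\cO)$. Moreover, $S_{(M,\cO)}$ is the union of these sets $S_{(H,\cO')}$.
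\end{cor}

\begin{proof}
We have $\fz_H^\circ\subset\fz_M$, so $Y_{(H,\cO')}\subset S_{(M,\cO)}$ by~\eqref{eqn:union}. Taking closures in $\fg_{(d)}$ gives the inclusion. The equality of orbits then follows from Corollary~\ref{cor:unique}. The last claim is immediate from~\eqref{eqn:union}.
\end{proof}

\begin{rmk}
Suppose that $M$ is a Levi factor of a parabolic subgroup $Q$ with nilradical $\fu_Q$. The set $G\cdot(\fz+\overline\cO+\fu_Q)$ is closed and irreducible, has dimension at most $d+r$, and contains $X$. So it equals $X$. Its nilpotent part is $G\cdot(\overline\cO+\fu_Q)$, and thus $\Ind_M^G(\cO)$ is the induced orbit in the sense of~\cite{LS}.
\end{rmk}

\subsection{Proof of Theorem~\ref{thm:main}}
The assertion about sheets follows from Lemma~\ref{lem:sheets} and Corollary~\ref{cor:unique}.

Suppose that two sheets meet at a point $x$, and let $Y_{(H,\cO')}$ be the class containing $x$. By~\eqref{eqn:union} and Corollary~\ref{cor:trans}, both sheets contain $S_{(H,\cO')}$. So they contain the same nilpotent orbit. Any two sheets in a connected component of $\fg_{(d)}$ are joined by a finite chain of sheets in which consecutive terms meet. The second assertion follows.\qed

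\subsection{Proof of Theorem~\ref{thm:class}}
Formula~\eqref{eqn:union} was proved above.

Next, let $X^{\mathrm{nor}}$ be the normalization of $X$. The general fibre of $\tX\to X$ is a single $\Gamma$-orbit, so the extension $k(\tX)^\Gamma/k(X)$ is purely inseparable. Hence the finite $G$-equivariant morphism $\tX/\Gamma\to X^{\mathrm{nor}}$ is bijective. The normalization of $S$ is the preimage of $S$ in $X^{\mathrm{nor}}$. Its $G$-orbits therefore correspond to the $\Gamma$-classes of $G$-orbits in $\varpi^{-1}(S)$. By Theorem~\ref{thm:fibres}, $f$ induces a $\Gamma$-equivariant bijection from the set of $G$-orbits in $\varpi^{-1}(S)$ to $\fz$. This gives the bijection with $\fz/\Gamma$.

By Lemma~\ref{lem:sheets}, it remains to show that $S_{(M,\cO)}$ is maximal if and only if $\cO$ is rigid in $M$. Suppose that $\cO=\Ind_L^M(\cO_L)$ for a toral centralizer $L\subsetneq M$. Then $L$ is a toral centralizer in $G$ by \S\ref{ss:classes}, and $S_{(M,\cO)}\subset S_{(L,\cO_L)}$ by Corollary~\ref{cor:trans}. The inclusion is strict by Lemma~\ref{lem:sheets}.

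Conversely, suppose that $S_{(M,\cO)}\subsetneq S_{(L,\cO_L)}$ for some pair $(L,\cO_L)$. Apply~\eqref{eqn:union} for this pair to a point of $Y_{(M,\cO)}$. It shows that $(M,\cO)$ is conjugate to $(H,\Ind_L^H(\cO_L))$ for some $H\supset L$. We have $H\ne L$ since the inclusion is strict. So $\cO$ is not rigid.\qed

\section{Computation of the induced orbit}\label{sec:comp}

\subsection{Springer representations}
For a character $\lambda$ of $T$, let $\cL_\lambda$ be the associated line bundle on $\cB$. To an irreducible closed subvariety $C\subset\cB$ of dimension $b$, attach the nonzero homogeneous polynomial
\[
v_C(\lambda)=\deg\bigl(c_1(\cL_\lambda)^b\cap[C]\bigr).
\]
For $x\in\fg$, let $E_G(x)$ be the $\Qlb$-span of the $v_C$, where $C$ runs over the components of $\cB_x$ of maximal dimension. This space depends only on the orbit of $x$. It is a form of the Joseph--Hotta model of Springer representations; see~\cite{Ho}.

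We use the Springer correspondence in the normalization of~\cite{BM}. For bad characteristic, see Xue~\cite{X1,X2}; here we may pass to the adjoint group. Let $e\in\cN_G$ and $b=\dim\cB_e$. Then $W$ acts on $\mathsf{H}^{2b}(\cB_e)$, compatibly with restriction from $\mathsf{H}^{2b}(\cB)$. The $G_e$-invariants in $\mathsf{H}^{2b}(\cB_e)$ form an irreducible representation, whose isomorphism class determines the orbit of $e$.

The ring $\mathsf{H}^*(\cB)$ is generated by the classes $c_1(\cL_\lambda)$. So $E_G(e)$ is dual to the image of the restriction map. This image is nonzero and consists of $G_e$-invariants. Hence $E_G(e)$ is an irreducible $W$-module of polynomials, and it determines the orbit of $e$.

\begin{thm}\label{thm:j}
Let $M\supset T$ be a toral centralizer, $n\in\cO\subset\cN_M$, and $e\in\Ind_M^G(\cO)$. Then $E_G(e)$ is the $W$-module generated by $E_M(n)$.
\end{thm}

\begin{proof}
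Let $s\in\fz_M^\circ$. By (J1), the Lie algebra of a Borel subgroup contains $s$ if and only if the subgroup contains a maximal torus of $M$. So $\cB_s$ is the disjoint union of the orbits $M\cdot wB\cong M/B_M$, where $w$ runs over the elements of $W$ with $wBw^{-1}\cap M=B_M$. These elements represent the cosets $W_M\backslash W$, where $W_M$ is the Weyl group of $M$.

On the orbit labelled by $w$, the bundle $\cL_\lambda$ restricts to $\cL_{w\lambda}$, and $\cB_{s+n}$ cuts out the Springer fibre of $n$ for $M$. Thus $\cB_{s+n}$ does not depend on $s\in\fz_M^\circ$. Since $E_M(n)$ is $W_M$-stable, $E_G(s+n)$ is the $W$-module generated by $E_M(n)$. By Theorem~\ref{thm:input}(2) for $M$ and for $G$, we have
\[
b:=\dim\cB_{s+n}=N_M-\tfrac12\dim\cO=N-\tfrac12\dim G\cdot e=\dim\cB_e .
\]

The point $e$ lies in the closure of $G\cdot(\fz_M^\circ+n)$. So there are a smooth connected curve $\Delta$, a point $o\in\Delta$, and a morphism $t\mapsto(g_t,s_t)$ from $\Delta\setminus\{o\}$ to $G\times\fz_M^\circ$, such that $t\mapsto g_t\cdot(s_t+n)$ extends to $\Delta$ with value $e$ at $o$.

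Let $C$ be a $b$-dimensional component of $\cB_{s+n}$. The closure of $\bigcup_{t\ne o}\{t\}\times g_tC$ in $\Delta\times\cB$ is flat and proper over $\Delta$. Its fibre at $o$ defines a $b$-dimensional cycle supported on $\cB_e$. Intersection numbers are constant in this family, so $v_C\in E_G(e)$.

Hence $E_G(s+n)$ is a nonzero $W$-submodule of the irreducible module $E_G(e)$, and the two are equal.
\end{proof}

\subsection{Examples}
Let $G$ be simple and adjoint. Suppose that a simple root $\alpha$ has coefficient $p$ in the highest root, and let $s\in\ft$ be the differential of the corresponding fundamental coweight. The roots of $M=G_s^\circ$ are those in which $\alpha$ has coefficient $0$ or $\pm p$. So $M$ is semisimple and lies in no proper parabolic subgroup, while $\fz_M=ks$ is a line.

The zero orbit is rigid, so $S_{(M,0)}$ is a sheet of dimension $\dim G/M+1$. By Theorem~\ref{thm:j}, the Springer representation of its nilpotent orbit is generated by the polynomial $\prod_\beta\langle\lambda,\beta^\vee\rangle$, where $\beta$ runs over the positive roots of $M$. In type $\mathbf{E}_8$ we obtain the following sheets.
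\[
\begin{array}{c|ccccc}
p&2&2&3&3&5\\ \hline
M&\mathbf{E}_7\mathbf{A}_1&\mathbf{D}_8&\mathbf{E}_6\mathbf{A}_2&\mathbf{A}_8&\mathbf{A}_4\mathbf{A}_4\\
\dim\Ind_M^G(0)&112&128&162&168&200
\end{array}
\]

In type $\mathbf{G}_2$ with $p=3$, the group $M$ is generated by the long root subgroups, and $d=6$. Here $X$ is the $7$-dimensional ideal of $\fg$ generated by the short root spaces. The nilpotent orbit in the sheet is that of a short root vector. It is not induced from any proper parabolic subgroup, since orbits induced in that way have dimension at least $10$.

\end{document}
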